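\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ov}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title{Smoothability, Koszul Homology, and Integral Closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{AMS 2020 {\em Mathematics Subject Classification}.
Primary 13B22; Secondary 13D02, 13D10, 14C05.}

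\begin{abstract}
We prove that every integrally closed ideal of finite colength in a complete local ring with algebraically closed residue field is a specialization of a radical ideal. In particular, such ideals define smoothable schemes, and the same holds for modules. The method also settles the question of Corso, Huneke, Katz, and Vasconcelos whether the annihilators of the nonzero Koszul homology modules of an unmixed ideal are integral over the ideal. In a Cohen--Macaulay local ring the answer is yes for the first homology, and yes for all the homology if the ideal has finite colength. For general unmixed ideals it is no in every homological degree greater than one, even in regular local rings.
\end{abstract}

\maketitle

An element $y$ of a Noetherian ring $R$ lies in the {\it integral closure} $\ov I$ of an ideal $I$ if it is a root of a polynomial $Y^m+\alpha_1Y^{m-1}+\cdots+\alpha_m$ with $\alpha_j\in I^j$, or equivalently, if $y\in IV$ for every homomorphism from $R$ to a discrete valuation ring $V$. Extending work of Itoh (\cite{It2}), Hong and Ulrich showed that, under mild hypotheses on $R$, an integrally closed ideal of height at least two remains integrally closed when a generic element is factored out (\cite[Theorem 2.1]{HU}). Hill and Lynn gave a version for general elements (\cite{HL}). Here we look in the opposite direction and ask which ideals specialize {\it to} a given integrally closed ideal.

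Our first main result, Theorem~\ref{smooth}, says that in the case of finite colength there is always a radical one. Let $(R,\m)$ be a complete local ring of positive dimension with algebraically closed residue field, of equal or mixed characteristic, and let $I$ be an integrally closed ideal of finite colength $\delta$. We find distinct prime ideals $Q_1,\ldots,Q_\delta$ of $S=R[[\tau]]$ such that each $S/Q_s$ is a discrete valuation ring with uniformizer $\tau$ and
\[ (Q_1\cap\cdots\cap Q_\delta)+(\tau)=IS+(\tau)\, . \]
Thus a zero-dimensional subscheme of a variety is {\it smoothable}, that is, a flat limit of distinct points, as soon as its ideal is integrally closed (Corollary~\ref{hilb}). All zero-dimensional subschemes of a smooth surface are smoothable (\cite{Fo}). This fails from dimension three on (\cite{Ia}), in dimension four already for length eight (\cite{CEVV}), and Hilbert schemes of points in higher dimension are very badly behaved (\cite{Je}). The best known general classes of smoothable ideals are the monomial ideals (\cite{Ha}) and the ideals in the linkage class of a complete intersection. To our knowledge, it was not known that integral closedness suffices.

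Smoothability yields numerical information about arbitrary $\m$--primary ideals. Write $\lambda$ for length, let $\ul a=a_1,\ldots,a_n$ generate $I$, and let $H_i=H_i(\ul a;R)$ denote Koszul homology. If $R$ is analytically unramified of dimension $d>0$ with perfect residue field, then
\[ \lambda(H_i)\ \geq\ \binom{n-d}{i}\,\lambda(R/\ov I)\, , \]
see Theorem~\ref{lengths}. The binomial coefficient is the one from the Buchsbaum--Eisenbud--Horrocks conjecture; for related questions see \cite{BL}.

Our second main result concerns the annihilators of these modules. They contain $I$ and may be larger. Corso, Huneke, Katz, and Vasconcelos devoted the paper \cite{CHKV} to the following problem.

\smallskip
\begin{center}
{\it If $I$ is unmixed and $H_i\neq 0$, is $\ann H_i$ contained in $\ov I$?}
\end{center}
\smallskip

\noindent
We take $R$ to be Cohen--Macaulay and local in this question, so that $H_i\ne0$ means $0\le i\le n-\height I$. (In a Buchsbaum ring, the higher Koszul homology of a system of parameters is killed by $\m$.) For $\m$--primary ideals, it is shown in \cite{CHKV} that $\ann H_1\cap (I:\m)\subset\ov I$ when $H_1\neq0$, so that $\ann H_1=I$ if $I$ is integrally closed. That paper also treats perfect ideals of height two and cases of the last nonvanishing homology module, and it proves $(\ann H_1)^2\subset \ov I$ for perfect Gorenstein ideals of height three. As far as we know, the question has remained open even for $H_1$ of an $\m$--primary ideal in a regular local ring.

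We answer it as follows. In {\it every} Noetherian local ring, and for {\it every} proper ideal $I$, one has
\[ \ann H_i\subset\ov I\qquad\mbox{for } 0\leq i\leq n-\ell(I)\, , \]
where $\ell(I)$ is the analytic spread. Moreover, $\ann H_1\subset \ov I$ whenever the associated primes of $I$ have height less than $n$. Both statements are special cases of Theorem~\ref{main}. Hence the answer is affirmative for $i=1$, and it is affirmative for all $i$ if $I$ is $\m$--primary, equimultiple, integrally closed, or strongly Cohen--Macaulay (Corollary~\ref{answer}). Without some such assumption it is negative for every $i\geq 2$: Theorem~\ref{counter} gives counterexamples that are perfect primary ideals in regular local rings.

The smoothing theorem was suggested by a lemma in \cite[Section 1]{HU}, which goes back to Itoh (\cite{It1}): the graded ring of a suitable filtration by fractional powers of $I$ is reduced. On a reduced scheme, any $\delta$-dimensional space of functions is interpolated by $\delta$ points, and one can try to spread these points out along curves in $\Spec R$. It turns out to be simpler to work with the curves directly, so the results of \cite{HU} are not used in the proofs. We obtain enough points by rescaling the parameter on each curve. This is akin to Hartshorne's treatment of monomial ideals in \cite{Ha}, and to the familiar degeneration of general points of a cone to its vertex. For the theorem on annihilators a single valuation is enough. We perturb $a_1,\ldots,a_n$ until they vanish along the graph of the valuation, which has codimension at most $\dim R$, and this forces Koszul homology to appear there. Cohen factorizations (\cite{AFH}) provide such a graph over an arbitrary local ring.

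The last section contains the versions for modules. An integrally closed submodule of finite colength in a free module gives a point on the principal component of the Quot scheme, and the theorem on annihilators extends to Buchsbaum--Rim and Eagon--Northcott complexes.

\bigskip

\section{A deformation theorem}

In this section we construct the deformation, for ideals and modules at the same time. Throughout the section, $(R,\m,k)$ is a complete Noetherian local ring of positive dimension, $k$ is algebraically closed, and $S=R[[\tau]]$.

Let $E$ be a submodule of a finitely generated free module $F$. Its {\it integral closure} $\ov E$ in $F$ consists of the elements of $F$ that are integral over the ideal generated by $E$ in the polynomial ring $\Sym(F)$. For $F=R$ this is the integral closure of an ideal. We refer to \cite{HSw} for the basic properties.

By a {\it curve} we mean a local homomorphism $\varphi:R\to V$ to a complete discrete valuation ring that induces an isomorphism of residue fields and satisfies $\varphi(\m)\neq0$. For every uniformizer $\pi$ of $V$, a curve extends to a surjection $S\to V$ with $\tau\mapsto\pi$. The first lemma is a form of the valuative criterion.

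\begin{Lemma}\label{curves}
Let $F$ be a finitely generated free $R$--module, $E\subset F$ a submodule of finite colength, and $y\in F\setminus\ov E$. Let $h\in R$ lie in no minimal prime. Then there are a curve $\varphi:R\to V$ with $\varphi(h)\ne0$ and an $R$--linear map $\theta:F\to V$ such that $\theta(y)\neq0$ and $\theta(E)\subset \pi\,\theta(y)V$, where $\pi$ is a uniformizer of $V$.
\end{Lemma}

\begin{proof}
Integral dependence can be tested modulo minimal primes, and the minimal primes of $\Sym(F)$ are extended from $R$. Thus we may assume that $R$ is a domain, still of positive dimension. Notice that $y\neq0$.

Let $A$ be the $R$--subalgebra of the quotient field of $\Sym(F)$ generated by the fractions $a/y$ with $a\in E$, and let $\mathfrak a$ be the $A$--ideal they generate. If $1$ were a polynomial without constant term in these fractions, multiplication by a power of $y$ would give an equation of integral dependence for $y$. Hence $A/\mathfrak a$ is a nonzero factor ring of $R$, and $\mathfrak n=\m A+\mathfrak a$ is a maximal ideal with residue field $k$.

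Choose $0\neq x\in h\m$ with $xF\subset E$. This element is regular on the completion $A'$ of $A_{\mathfrak n}$, hence is part of a system of parameters. So $A'$ has a prime $P$ with $\dim A'/P=1$ and $x\notin P$. The normalization $V$ of $A'/P$ is a complete discrete valuation ring, finite over $A'/P$. Its residue field is $k$ because $k$ is algebraically closed. The natural map $\varphi:R\to V$ satisfies $\varphi(x)\neq0$, so it is a curve and $\varphi(h)\ne0$.

For $z\in F$ let $\theta(z)$ be the image in $V$ of $xz/y\in A$. Then $\theta(y)=\varphi(x)$ and $\theta(E)\subset\varphi(x)\,\mathfrak aV\subset\pi\,\theta(y)V$.
\end{proof}

\begin{Theorem}\label{deform}
Let $F$ be a finitely generated free $R$--module and $E\subset F$ an integrally closed submodule with $\delta=\lambda(F/E)<\infty$. Let $h\in R$ lie in no minimal prime. Then there are distinct prime ideals $Q_1,\ldots,Q_\delta$ of $S$ and a factor module $B$ of $S\otimes_RF$ with these properties:
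\begin{enumerate}[{\rm (a)}]
\item Each $S/Q_s$ is a discrete valuation ring with uniformizer $\tau$, and $h\notin Q_s$.
\item The module $B$ embeds into $\bigoplus_{s=1}^\delta S/Q_s$ with a cokernel of finite length. In particular, $\tau$ is regular on $B$.
\item The kernel of the natural surjection $F\to B/\tau B$ is $E$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We may assume that $\delta>0$. By Lemma~\ref{curves} and since $F/E$ has finite length, there are finitely many curves $\varphi_\alpha:R\to V_\alpha$ with $\varphi_\alpha(h)\ne0$, $R$--linear maps $\theta_\alpha:F\to V_\alpha$, and positive integers $m_\alpha$ such that $E=\bigcap_\alpha\theta_\alpha^{-1}(\pi_\alpha^{m_\alpha}V_\alpha)$. Here $\pi_\alpha$ is a uniformizer of $V_\alpha$. Multiplying each $\theta_\alpha$ by a power of $\pi_\alpha$, we may assume that all $m_\alpha$ are equal to one integer $m$. Set
\[ F_j=\bigcap_\alpha\theta_\alpha^{-1}(\pi_\alpha^jV_\alpha)\qquad\mbox{and}\qquad G=\bigoplus_{j=0}^{m-1}F_j/F_{j+1}\, . \]
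Then $F_0=F$, $F_m=E$, and $\m F_j\subset F_{j+1}$. Hence $G$ is a $k$--vector space of dimension $\delta$.

Let $\zeta$ range over a set of representatives in $R$ for $k\setminus\{0\}$, and write $\ov\zeta$ for its residue class. Let $Q_{\alpha,\zeta}$ be the kernel of the surjection $S\to V_\alpha$ that extends $\varphi_\alpha$ and sends $\tau$ to $\zeta\pi_\alpha$. Define a $k$--linear form $\varepsilon_{\alpha,\zeta}:G\to k$ by
\[ \varepsilon_{\alpha,\zeta}(y+F_{j+1})=\frac{\theta_\alpha(y)}{(\zeta\pi_\alpha)^j}\ \bmod \pi_\alpha\qquad\mbox{for } y\in F_j\, . \]
We make two observations.

First, let $g=\sum_jg_j$ be a nonzero element of $G$. By the definition of the filtration there is an $\alpha$ such that $\varepsilon_{\alpha,1}(g_j)\neq0$ for some $j$. Therefore
\[ \varepsilon_{\alpha,\zeta}(g)=\sum_j\ov\zeta^{\,-j}\,\varepsilon_{\alpha,1}(g_j) \]
is nonzero for all but finitely many $\zeta$.

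Second, for fixed $\alpha$, a given prime $Q$ equals $Q_{\alpha,\zeta}$ for only finitely many $\zeta$. Indeed, choose $x\in\m$ with $\varphi_\alpha(x)=u\pi_\alpha^j$, where $u$ is a unit and $j\geq1$. The residue class in $k$ of the unit $x/\tau^j$ of $S/Q$ depends only on $Q$, and it equals $\ov u\,\ov\zeta^{\,-j}$.

We now choose $\delta$ pairs $(\alpha_s,\zeta_s)$, one after the other, so that the forms $\varepsilon_s=\varepsilon_{\alpha_s,\zeta_s}$ are linearly independent and the primes $Q_s=Q_{\alpha_s,\zeta_s}$ are distinct. As long as fewer than $\delta$ pairs have been chosen, their forms vanish on some $g\ne0$. Since $k$ is infinite, the two observations then provide a pair whose form does not vanish on $g$ and whose prime is new. The resulting map $(\varepsilon_1,\ldots,\varepsilon_\delta):G\to k^\delta$ is an isomorphism, and (a) holds.

Let $W=\bigoplus_sS/Q_s=\bigoplus_sV_{\alpha_s}$. The maps $\theta_{\alpha_s}$ define an $S$--linear map $\Theta:S\otimes_RF\to W$, and we let $B$ be its image. For $y\in F_j$ we have $\Theta(y)\in\tau^jW$. If $j<m$, the class of $\tau^{-j}\Theta(y)$ in $W/\tau W=k^\delta$ is $(\varepsilon_s(y+F_{j+1}))_s$. By Nakayama's Lemma, the elements $\tau^{-j}\Theta(y)$ with $y\in F_j$ and $0\le j\leq m-1$ generate the $S$--module $W$. It follows that
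\[ \tau^{m-1}W\subset B\, , \]
which proves (b).

The same containment gives $\Theta(E)\subset\tau^mW\subset\tau B$. Hence $F/E$ maps onto $B/\tau B$. As $\tau$ is regular on $W$ and $W/B$ has finite length, the Snake Lemma shows that $\lambda(B/\tau B)=\lambda(W/\tau W)=\delta$. So the surjection $F/E\to B/\tau B$ is an isomorphism, which is (c).
\end{proof}

\medskip

\section{Smoothability of integrally closed ideals}

We now apply Theorem~\ref{deform} to ideals and draw geometric and numerical conclusions.

\begin{Theorem}\label{smooth}
Let $(R,\m)$ be a complete Noetherian local ring of positive dimension with algebraically closed residue field. Let $I$ be an integrally closed $\m$--primary ideal, $\delta=\lambda(R/I)$, and $S=R[[\tau]]$. Then there are distinct prime ideals $Q_1,\ldots,Q_\delta$ of $S$ such that each $S/Q_s$ is a discrete valuation ring with uniformizer $\tau$, and the radical ideal $J=Q_1\cap\cdots\cap Q_\delta$ satisfies
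\[ J+(\tau)=IS+(\tau)\, . \]
If $R$ is reduced, one can arrange that all the rings $S_{Q_s}$ are regular.
\end{Theorem}

\begin{proof}
Apply Theorem~\ref{deform} with $F=R$ and write $B=S/J$. By part (b), the image of $1\in B$ in $\bigoplus_s S/Q_s$ has no zero coordinate. Its annihilator $J$ is therefore $Q_1\cap\cdots\cap Q_\delta$. The asserted equality is part (c).

If $R$ is reduced, its regular locus is open and dense, so we may choose $h$ with $R_h$ regular. The map $R\to S$ is flat with regular fibers because $R[\tau]$ is excellent. Hence $S_h$ is regular.
\end{proof}

A subscheme $Z$ of length $\delta$ in a quasi-projective scheme $X$ over an algebraically closed field is {\it smoothable in} $X$ if it lies in the closure, in the Hilbert scheme of $X$, of the locus of $\delta$ distinct points.

\begin{Corollary}\label{hilb}
Let $X$ be a quasi-projective scheme over an algebraically closed field $k$, and let $Z\subset X$ be a zero-dimensional closed subscheme. If the ideal of $Z$ in ${\mathcal O}_{X,x}$ is integrally closed for every $x\in Z$, then $Z$ is smoothable in $X$.
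\end{Corollary}

\begin{proof}
We may treat each point $x$ of $Z$ separately. If $\dim{\mathcal O}_{X,x}=0$, then $Z$ is reduced at $x$, since an integrally closed ideal contains the nilradical. Otherwise let $R$ be the completion of ${\mathcal O}_{X,x}$. The ideal $I$ of $Z$ in $R$ is still integrally closed (\cite[9.1.1]{HSw}). Let $J$ be as in Theorem~\ref{smooth}. The complete ring $S/J$ is finite and torsion-free over $k[[\tau]]$, with special fiber $R/I$. By Nakayama's Lemma it defines a closed subscheme of $X\times\Spec k[[\tau]]$. This is a flat family whose generic fiber consists of $\delta$ distinct $k((\tau))$--rational points.
\end{proof}

The first part of the next corollary is an intrinsic form of this result. The second part applies to schemes that need not be smoothable themselves.

\begin{Corollary}\label{subschemes}
Let $k$ be an algebraically closed field.
\begin{enumerate}[{\rm (a)}]
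\item The spectrum of any $k$--subalgebra of a finite product of rings of the form $k[t]/(t^m)$ is smoothable in an affine space.
\item Every zero-dimensional subscheme $Z$ of a smooth $d$-dimensional quasi-projective $k$--variety contains a smoothable subscheme of length at least $\lambda({\mathcal O}_Z)/d!$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) We may assume that the subalgebra is local, say $R/I$ with $R$ a power series ring over $k$. Each of the maps $R\to k[t]/(t^m)$ lifts to $k[[t]]$. Thus $I$ is an intersection of contractions of ideals of discrete valuation rings, and hence is integrally closed.

(b) Let $I$ be the ideal of $Z$ in a local ring $R$ of the variety. Lech's inequality $e(\ov I)\le d!\,\lambda(R/\ov I)$ (\cite{Le}) gives
\[ \lambda(R/I)\leq e(I)=e(\ov I)\leq d!\,\lambda(R/\ov I)\, . \]
Now apply Corollary~\ref{hilb} to the subscheme defined by the ideals $\ov I$.
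\end{proof}

\begin{Theorem}\label{lengths}
Let $(R,\m)$ be an analytically unramified Noetherian local ring of dimension $d>0$ with perfect residue field, and let $I=(a_1,\ldots,a_n)$ be an $\m$--primary ideal.
\begin{enumerate}[{\rm (a)}]
\item For every $i\geq0$ one has $\displaystyle\lambda(H_i(\ul a;R))\geq\binom{n-d}{i}\lambda(R/\ov I)$.
\item If $\widehat R$ is equidimensional, then $\displaystyle\lambda(R/(\ov I)^j)\geq\binom{j+d-1}{d}\lambda(R/\ov I)$ for every $j\geq1$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We replace $R$ by the completion of the strict henselization of $\widehat R$. This preserves the hypotheses and all the lengths in question, because the integral closure of an $\m$--primary ideal commutes with completion and with direct limits of \'etale extensions. Thus $R$ is complete and reduced, with algebraically closed residue field.

Apply Theorem~\ref{smooth} to $\ov I$, with all $S_{Q_s}$ regular. Write $d_s=\dim S_{Q_s}$. Then $d_s\leq d$, and equality holds if $R$ is equidimensional. If $L$ is a finitely generated $S$--module such that $L/\tau L$ has finite length, the associativity formula for the multiplicity of $\tau$ on $L$ gives
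\begin{equation}\label{semicont}
\lambda(L/\tau L)\geq\sum_{s=1}^\delta\lambda(L_{Q_s})\, .
\end{equation}
Part (b) is the case $L=S/J^j$.

For (a), choose $b_1,\ldots,b_n\in J$ with $b_j\equiv a_j\bmod\tau$. We claim that these elements can be made to generate the maximal ideal of every $S_{Q_s}$. The $Q_s$ extend to distinct maximal ideals of $S[1/\tau]$, and $n\geq d\geq d_s$. By the Chinese Remainder Theorem there are $g_1,\ldots,g_n\in J$ that span the cotangent space of every $S_{Q_s}$. In a basis of that space, some maximal minor of the matrix of the vectors $b_j+Tg_j$ is a nonzero polynomial in the variable $T$. The powers of $\tau$ are distinct in the residue field of $S_{Q_s}$. Hence the elements $b_j+\tau^Ng_j$ have the claimed property for $N\gg0$, and we call them $b_j$ again.

Let $L=H_i(\ul b;S)$. Then $\lambda(L_{Q_s})=\binom{n-d_s}{i}\geq\binom{n-d}{i}$. The exact sequence $0\to S\stackrel{\tau}{\to}S\to R\to0$ gives an embedding $L/\tau L\hookrightarrow H_i(\ul a;R)$. Now (a) follows from (\ref{semicont}).
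\end{proof}

Letting $j$ tend to infinity in part (b), one recovers for these rings the inequality $e(I)\geq\lambda(R/\ov I)$ of Ma, Quy, and Smirnov (\cite{MQS}).

\bigskip

\section{Annihilators of Koszul homology}

In this section we make no assumptions on residue fields, and ideals need not have finite colength. The zero module has infinite depth. We use the depth sensitivity and rigidity of the Koszul complex (\cite[1.6.17 and 1.6.31]{BH}): if $N\neq0$ is a finitely generated module over a Noetherian local ring and $\ul z$ is a sequence of $t$ elements of the maximal ideal, then
\begin{equation}\label{koszul}
H_j(\ul z;N)\neq0\quad\mbox{if and only if}\quad 0\leq j\leq t-\grade((\ul z),N)\, .
\end{equation}

The next lemma provides a substitute for the ring $R[[\tau]]$ of Section 1.

\begin{Lemma}\label{graph}
Let $(R,\m)$ be a Noetherian local ring and $\varphi:R\to V$ a local homomorphism, with kernel $\q$, to a complete discrete valuation ring with uniformizer $\pi$. Let $R'=R[\tau]_{(\m,\tau)}$. Then there is a Noetherian local ring $S$, flat over $R'$ and with maximal ideal $(\m,\tau)S$, and a surjection of $R$--algebras $S\to V$ with $\tau\mapsto\pi$. The kernel $Q$ of this surjection satisfies
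\[ \height Q\leq\height\q+\dim R/\q\, . \]
\end{Lemma}

\begin{proof}
By \cite[Theorem 1.1]{AFH}, a local homomorphism into a complete local ring factors as a flat local homomorphism with regular closed fiber, followed by a surjection. Apply this to the map $R'\to V$ with $\tau\mapsto\pi$, to obtain $R'\to S'\to V$. Since $(\m,\tau)V$ is the maximal ideal of $V$, the kernel of $S'\to V$ contains elements $z_1,\ldots,z_t$ that map to a regular system of parameters of $S'/(\m,\tau)S'$. The ring $S=S'/(z_1,\ldots,z_t)$ is flat over $R'$ (\cite[Corollary to Theorem 22.5]{Mat}), has maximal ideal $(\m,\tau)S$, and maps onto $V$.

By flatness, $\dim S/\q S=\dim R/\q+1$. As $Q\cap R=\q$ and $\dim S/Q=1$, we get
\[ \height Q=\height\q+\height(Q/\q S)\leq\height\q+\dim R/\q\, . \qedhere \]
\end{proof}

\begin{Proposition}\label{valuative}
Let $R$, $\varphi$, and $\q$ be as in Lemma~\ref{graph}, and let $d$ be an integer with $d\geq\height\q+\dim R/\q$. Let $M$ be a finitely generated $R$--module with $M_\q\neq0$, let $I=(a_1,\ldots,a_n)$ be an ideal, and write $H_k=H_k(\ul a;M)$. Let $i\geq0$ and assume that
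\[ \depth H_k>d-n+k\qquad\mbox{for } 0\leq k<i\, . \]
Then $\varphi(c)\in IV$ for every $c\in\ann H_i$.
\end{Proposition}

\begin{proof}
Let $m\geq1$ be an integer with $IV\subset\pi^mV$. It suffices to show that $\varphi(c)\in\pi^mV$. Take $S$ and $Q$ from Lemma~\ref{graph}, and set
\[ N=M\otimes_RS\, ,\qquad \ov S=S/\tau^mS\, ,\qquad \ov N=N/\tau^mN\, . \]
Since $S$ is flat over $R'$, the element $\tau$ is regular on $N$, and $\ov S$ is flat over $R$ with Artinian closed fiber. Therefore $\ov H_k:=H_k(\ul a;\ov N)$ equals $H_k\otimes_R\ov S$ and has the same depth as $H_k$. In particular, $c\ov H_i=0$.

We first perturb the generators. Since $S$ maps onto $V$, there are $y_j\in S$ such that
\[ b_j=a_j-\tau^my_j\in Q\qquad\mbox{for } 1\leq j\leq n\, . \]

Next let $r=\max\{0,d-n+i\}$. We claim that there is a sequence $\ul x=x_1,\ldots,x_r$ in $Q$ such that
\begin{equation}\label{killed}
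c\,H_i(\ul a,\ul x;\ov N)=0\, .
\end{equation}
This is clear if $r=0$, so let $r=d-n+i>0$. The ideal $Q\ov S$ is primary to the maximal ideal. By our assumption and prime avoidance we can therefore choose $x_1,\ldots,x_r\in Q$ so that, for each $k<i$ with $\ov H_k\neq0$, the elements $x_l$ with $l\le d-n+k+1$ form a regular sequence on $\ov H_k$. As $i-k>r-(d-n+k+1)$, it follows from (\ref{koszul}) that $H_{i-k}(\ul x;\ov H_k)=0$ for all $k<i$. The spectral sequence
\[ E^2_{j,k}=H_j(\ul x;\ov H_k)\ \Longrightarrow\ H_{j+k}(\ul a,\ul x;\ov N) \]
now shows that $H_i(\ul a,\ul x;\ov N)$ is a homomorphic image of $\ov H_i$. This proves (\ref{killed}).

Consider the finitely generated $S$--module $L=H_i(\ul b,\ul x;N)$. The elements $b_j$ and $a_j$ act in the same way on $\ov N$. Hence the exact sequence
\[ 0\longrightarrow N\stackrel{\tau^m}{\longrightarrow}N\longrightarrow\ov N\longrightarrow0 \]
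gives an embedding $L/\tau^mL\hookrightarrow H_i(\ul a,\ul x;\ov N)$. From (\ref{killed}) we obtain
\begin{equation}\label{inclusion}
cL\subset\tau^mL\, .
\end{equation}

On the other hand, the $n+r$ elements $\ul b,\ul x$ lie in $Q$. The module $N_Q=M_\q\otimes_{R_\q}S_Q$ is nonzero and has dimension at most $\height Q\leq d$. Since $i\leq n+r-d$, we see from (\ref{koszul}) that $L_Q\neq0$. Thus $L/QL$ is a finitely generated $V$--module of positive rank, and so $L$ maps onto $V$. Now (\ref{inclusion}) gives $\varphi(c)V\subset\pi^mV$.
\end{proof}

We can now prove the second main result.

\begin{Theorem}\label{main}
Let $R$ be a Noetherian ring, $I=(a_1,\ldots,a_n)$ an ideal, $M$ a finitely generated faithful $R$--module, and $H_k=H_k(\ul a;M)$. Let $i\geq0$ and assume that
\begin{equation}\label{hyp}
\depth\,(H_k)_\p>\ell(I_\p)-n+k
\end{equation}
for $0\leq k<i$ and every associated prime $\p$ of $\ov I$. Then $\ann H_i\subset\ov I$.
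\end{Theorem}

\begin{proof}
Suppose that $c\in\ann H_i$ and $c\notin\ov I$. A minimal prime $\p$ of $\ov I:c$ is associated to $\ov I$. We localize at $\p$ and complete. Integral closure commutes with localization, and integral dependence descends along faithfully flat maps. Hence we may assume that $(R,\m)$ is complete, that (\ref{hyp}) holds at $\m$, that $c\notin\ov I$, and that $\m^tc\subset\ov I$ for some $t$. There is a minimal prime $\q$ such that $c\notin\ov{ID}$, where $D=R/\q$. Notice that $\m^tcD\subset\ov{ID}$.

We claim that $\dim D\leq\ell(I)$ and that there is an injective local homomorphism from $D$ to a complete discrete valuation ring $V$ with $c\notin IV$. If $ID=0$, then $c$ is a nonzero element of $D$ killed by $\m^t$. So $D$ is a field, and we take $V=D[[\pi]]$.

Suppose that $ID\neq0$. The maximal ideal of $D$ is associated to $\ov{ID}$. McAdam's theorem says that in a formally equidimensional local ring this forces the analytic spread to be maximal (\cite{Mc}, \cite[5.4.6]{HSw}). Thus $\dim D=\ell(ID)\leq\ell(I)$. By the valuative criterion there is a discrete valuation ring $V$ between $D$ and its quotient field with $c\notin IV$. Since $\m^tc\subset IV$, the map $D\to V$ is local. Completing $V$ proves the claim.

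As $M_\q\ne0$, Proposition~\ref{valuative} applies with $d=\ell(I)$. It gives $c\in IV$, a contradiction.
\end{proof}

\begin{Corollary}\label{general}
Let $R$ be a Noetherian ring and $I=(a_1,\ldots,a_n)$ a proper ideal.
\begin{enumerate}[{\rm (a)}]
\item Let $M$ be a finitely generated faithful $R$--module. If $R$ is local and $0\leq i\leq n-\ell(I)$, or if $0\leq i\leq n-\dim R$, then $\ann H_i(\ul a;M)\subset\ov I$.
\item If every associated prime of $I$ has height less than $n$, then $\ann H_1(\ul a;R)\subset\ov I$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For $\p\supset I$ one has $\ell(I_\p)\leq\min\{n,\height\p\}$, and $\ell(I_\p)\leq\ell(I)$ if $R$ is local. Thus in (a) the right hand side of (\ref{hyp}) is negative for all $k<i$.

In (b) we need $\depth\,(R/I)_\p>\ell(I_\p)-n$. If $\p$ is associated to $I$, the right hand side is negative. Otherwise the left hand side is positive and the right hand side is not.
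\end{proof}

The ideal $I=(x^2,xy)$ of $k[[x,y]]$ has $n=\ell(I)=2$ and $\ann H_1=(x)\not\subset\ov I$. So the range in (a) cannot be extended, and the hypothesis in (b) cannot be dropped.

\begin{Corollary}\label{answer}
Let $(R,\m)$ be a Cohen--Macaulay local ring, $I=(a_1,\ldots,a_n)$ an unmixed proper ideal, and $H_k=H_k(\ul a;R)$. Suppose that $H_i\neq0$. Then $\ann H_i\subset\ov I$ in each of these cases:
\begin{enumerate}[{\rm (a)}]
\item $i=1$;
\item $I$ is equimultiple, for instance $\m$--primary;
\item $\ov I$ has no embedded primes;
\item $H_0,\ldots,H_{i-1}$ are Cohen--Macaulay modules.
\end{enumerate}
In particular, if $I$ is integrally closed, then every nonzero $H_i$ is a faithful $R/I$--module.
\end{Corollary}

\begin{proof}
Let $g=\height I$. By (\ref{koszul}) we have $i\leq n-g$. Cases (a) and (b) follow from Corollary~\ref{general}. In case (c), every associated prime $\p$ of $\ov I$ has height $g$, so the right hand side of (\ref{hyp}) is negative for $k<i$.

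In case (d), let $k<i$. Applying (\ref{koszul}) at the minimal primes of $I$ shows that $H_k$ has support $V(I)$. Hence for $\p\supset I$,
\[ \depth\,(H_k)_\p=\height\p-g\geq\ell(I_\p)-g>\ell(I_\p)-n+k\, . \]
Thus Theorem~\ref{main} applies in both cases.
\end{proof}

Case (d) covers all the Koszul homology of any ideal in the linkage class of a complete intersection in a Gorenstein local ring (\cite{Hu}), and hence of perfect Gorenstein ideals of height three in such a ring.

\bigskip

\section{Unmixed ideals in regular local rings}

We now show that case (a) of Corollary~\ref{answer} does not extend to any $i\geq2$.

\begin{Theorem}\label{counter}
For every $i\geq2$ there are a regular local ring $T$ and a perfect primary ideal $\mathfrak a\subset T$ such that the Koszul homology $H_i$ of a minimal generating set of $\mathfrak a$ is nonzero and $\ann H_i\not\subset\ov{\mathfrak a}$. For $i=2$ one can take $\dim T=11$ and $\height\mathfrak a=4$.
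\end{Theorem}

\begin{proof}
Let $r=i+1$ and $N=2^r-1$. Take a smooth complete intersection curve of $r$ quadrics in ${\mathbb P}^{r+1}_\CC$, and let $X\subset{\mathbb P}^r_\CC$ be a general hyperplane section. Then $X$ consists of $2^r$ reduced points, which we label $0,1,\ldots,N$. By the General Position Theorem (\cite[p.~109]{ACGH}), any $r+1$ of them are linearly independent. Hence they impose independent conditions on forms of every positive degree.

Let $A=\CC[y_0,\ldots,y_r]/(q_1,\ldots,q_r)$ be the homogeneous coordinate ring of $X$, and let $t\in A$ be a linear form that vanishes at no point of $X$. Evaluation gives a graded embedding
\[ A\subset\widetilde A=\prod_{p=0}^N\CC[t]\, . \]
Since $A$ has Hilbert series $(1+z)^r/(1-z)$, we have $A_j=\widetilde A_j$ for $j\geq r$. Let $e_0,\ldots,e_N$ be the primitive idempotents of $\widetilde A$. Adjoin variables $u=u_1,\ldots,u_N$ of degree zero, and write $R=A[u]\subset\widetilde R=\widetilde A[u]$. In $R$ consider
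\[ c=e_0t^r\, ,\qquad f_p=(e_p-u_pe_0)\,t^r\quad(1\leq p\leq N)\, ,\qquad I=(f_1,\ldots,f_N,tc)\, . \]
The elements $c,f_1,\ldots,f_N$ form a basis of the $\CC[u]$--module $R_r$. Moreover, $I$ contains $R_j$ for $j>r$, because $e_0t^{r+1}=tc$ and $e_pt^{r+1}=tf_p+u_p\,tc$. Hence $R/I$ is a finitely generated free $\CC[u]$--module.

We first claim that
\begin{equation}\label{first}
c\,H_k(\ul f;R)=0\qquad\mbox{for } 1\leq k\leq i\, .
\end{equation}
Grade the Koszul complex $K=K(\ul f;R)$ so that its basis elements $w_1,\ldots,w_N$ have degree $r$. As $c$ has degree $r$, it suffices to prove that $H_k(\ul f;R)_j=0$ unless $kr<j\leq(k+1)r$. For $j<kr$ we have $(K_k)_j=0$. For $j=kr$ the differential is injective on $(K_k)_j$, since the $f_p$ are part of a basis of $R_r$.

Let $j=(k+1)r+l$ with $l\geq1$, write $C=\widetilde R/R$, and consider the exact sequence
\[ H_{k+1}(\ul f;\widetilde R)_j\stackrel{\rho}{\longrightarrow}H_{k+1}(\ul f;C)_j\longrightarrow H_k(\ul f;R)_j\longrightarrow H_k(\ul f;\widetilde R)_j\, . \]
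On each factor $\CC[u][t]$ of $\widetilde R$, the sequence $\ul f$ is $t^r$ times a sequence in $\CC[u]$, namely a unit vector or $-u_1,\ldots,-u_N$. The Koszul complexes of these sequences over $\CC[u]$ are exact in positive homological degrees. Since $j\geq(k+1)r$, it follows that $H_k(\ul f;\widetilde R)_j=0$.

It remains to see that $\rho$ is surjective. The module $C$ is concentrated in degrees $0,\ldots,r-1$, so it is killed by $\ul f$. Therefore
\[ H_{k+1}(\ul f;C)_j=\bigoplus_\sigma w_\sigma\otimes C_l\, , \]
where $\sigma$ ranges over the subsets of $\{1,\ldots,N\}$ with $k+1$ elements and $w_\sigma$ is the corresponding exterior product. The set $\sigma\cup\{0\}$ has at most $r+1$ points, so it imposes independent conditions on $A_l$. Hence $C_l$ is generated over $\CC[u]$ by the classes of the elements $e_pt^l$ with $p\notin\sigma\cup\{0\}$. For such $p$ we have $f_qe_p=0$ for all $q\in\sigma$, so $w_\sigma\otimes e_pt^l$ is a cycle in $K(\ul f;\widetilde R)$. Thus $\rho$ is surjective, and (\ref{first}) is proved.

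Next we claim that $c\,H_i(\ul f,tc;R)=0$. Let $w$ be the additional basis element, with $\partial w=tc$. A cycle of homological degree $i$ has the form $z+w\wedge z'$, where $z\in K_i$, $z'\in K_{i-1}$, $\partial z'=0$, and $\partial z=-tcz'$. Since $i-1\geq1$, (\ref{first}) gives $cz'=\partial z''$ for some $z''\in K_i$. Then $z+tz''$ is a cycle in $K_i$, so $c(z+tz'')$ is a boundary, again by (\ref{first}). The claim follows from the identity
\[ c\,(z+w\wedge z')=c\,(z+tz'')-\partial(w\wedge z'')\, . \]

Finally, let $T$ be the localization of $\CC[y_0,\ldots,y_r,u]$ at the origin, and let $\mathfrak a\subset T$ be generated by $q_1,\ldots,q_r$ and by homogeneous lifts of $f_1,\ldots,f_N,tc$. These generators are minimal, as one sees by setting $u=0$. The ring $T/\mathfrak a$ is a localization of $R/I$. So $\mathfrak a$ is perfect and primary to $(y_0,\ldots,y_r)$, of height $r+1$.

The quadrics form a regular sequence, so the $i$th Koszul homology $H_i$ of the $r+N+1$ generators of $\mathfrak a$ is a localization of $H_i(\ul f,tc;R)$. It is killed by a lift of $c$, and it is nonzero by (\ref{koszul}) because $i\leq N$. Setting $u=0$ and projecting onto the factor $p=0$ of $\widetilde A$ defines a local homomorphism $T\to\CC[[t]]$. It sends the lift of $c$ to $t^r$, whereas $\mathfrak a\,\CC[[t]]=(t^{r+1})$. Hence that lift is not in $\ov{\mathfrak a}$.

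For $i=2$ we have $r=3$ and $N=7$, which gives the numbers in the statement.
\end{proof}

\medskip

\section{Integral closures of modules}

Both main results have counterparts for modules. The first one is already contained in Theorem~\ref{deform}.

\begin{Theorem}\label{quot}
Let $X$ be a quasi-projective variety of positive dimension over an algebraically closed field $k$. Let ${\mathcal F}$ be a vector bundle on $X$ and ${\mathcal E}\subset{\mathcal F}$ a subsheaf of finite colength $\delta$ whose stalks are integrally closed in those of ${\mathcal F}$. Then ${\mathcal F}/{\mathcal E}$ lies in the closure, in the Quot scheme, of the locus of quotients supported at $\delta$ distinct points.
\end{Theorem}

\begin{proof}
As in Corollary~\ref{hilb}, we work at one point and complete. The module $B$ of Theorem~\ref{deform} is finite and free over $k[[\tau]]$. It defines a flat family of quotients of ${\mathcal F}$ with the given special fiber. Its generic fiber is the direct sum of the residue fields of the distinct primes $Q_s$.
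\end{proof}

For the second one, we apply Theorem~\ref{main} to a generic determinantal module. We refer to \cite[A2.6]{E} for the complexes in the statement.

\begin{Theorem}\label{BR}
Let $R$ be a Noetherian ring of finite dimension $d$, and let $\psi$ be an $e$ by $n$ matrix over $R$ with $n\geq e\ge1$. Let $E\subset F=R^e$ be the submodule generated by the columns of $\psi$, and let ${\mathcal C}(\psi)$ be the Buchsbaum--Rim complex or the Eagon--Northcott complex of $\psi$. Then
\[ \big(\ann H_i({\mathcal C}(\psi))\big)\,F\subset\ov E\qquad\mbox{for } 0\leq i\leq n-e+1-d\, . \]
\end{Theorem}

\begin{proof}
Let $Y$ be an $e$ by $n$ matrix of variables. The complex ${\mathcal C}(Y)$ is a free resolution of an $R[Y]$--module $M$ whose support is defined by the ideal of maximal minors $I_e(Y)$, which has grade $n-e+1$. Hence the ring $D=R[Y]/\ann M$ has dimension at most $d+en-(n-e+1)$. Write $Y-\psi$ for the sequence of the $en$ entries of this matrix. It is a regular sequence with factor ring $R$, so
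\[ H_i({\mathcal C}(\psi))\cong\Tor_i^{R[Y]}(M,R)\cong H_i(Y-\psi;M)\, . \]
Let $c\in R$ annihilate this module. Since $i\leq en-\dim D$, Corollary~\ref{general}(a) shows that $c$ is integral over $(Y-\psi)D$.

Let $R\to V$ be a homomorphism to a discrete valuation ring with uniformizer $\pi$, and let $VE\subset V^e$ be the submodule generated by the image of $E$. By the valuative criterion it suffices to prove that $cV^e\subset VE$. We may assume that $VE\neq V^e$. Let $m\geq1$ be any integer such that $\pi^mV$ contains the annihilator of $V^e/VE$. The Smith normal form shows that there is a matrix $\psi'$ over $V$ of rank less than $e$ with $\psi'\equiv\psi\bmod\pi^m$. Sending $Y$ to $\psi'$ defines a homomorphism $D\to V$ that maps $(Y-\psi)D$ into $\pi^mV$. Thus $c\in\pi^mV$. As this holds for every such $m$, the element $c$ annihilates $V^e/VE$.
\end{proof}

If $R$ is a Cohen--Macaulay local ring and $F/E$ is a nonzero module of finite length, then $H_i({\mathcal C}(\psi))=0$ for $i>n-e+1-d$. In that case Theorem~\ref{BR} applies to every nonzero homology module.

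\bigskip

\end{document}
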